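\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\by}{\mathbf y}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\kb}{\bar k}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
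\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}

\title[The higher arithmetic inner product formula]{The higher arithmetic inner product formula\\ for unitary groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng, Yun and Zhang assembled the special cycles on moduli stacks of Hermitian shtukas into higher theta series. We prove the inner product formula for the resulting higher theta lifts between unitary groups in $2m$ variables. For every $m$, every even number $r$ of legs and arbitrary level, the intersection number of two lifts is the $r^{\rm th}$ central derivative of the standard $L$-function, times the expected local doubling integrals. The Langlands parameter is assumed to be irreducible and to satisfy a mild condition on its monodromy. We also show that the first non-zero lift occurs when $r$ is the Selmer rank, and that it generates the determinant of the Selmer group. The proof derives the formula for derivatives from the formula for central \emph{values} of auxiliary twists, through congruences modulo high powers of $\ell$.
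\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rallis discovered that the Petersson norm of a theta lift is a special value of a standard $L$-function \cite{Ral}. Kudla proposed an arithmetic version, in which the theta kernel is a generating series of special cycles and the value becomes a first derivative \cite{Kud}. This \emph{arithmetic inner product formula} is a higher-dimensional form of the Gross--Zagier formula. For unitary Shimura varieties it was proved, under local hypotheses, by Li and Liu \cite{LL}.

Over function fields, Yun and Zhang found that shtukas with $r$ legs see the $r^{\rm th}$ derivative \cite{YZ}. Feng, Yun and Zhang then constructed higher theta series on moduli stacks of Hermitian shtukas and conjectured their modularity \cite{FYZ2}. That conjecture was the subject of \cite{FYZ3,FK} and is proved in \cite{FYZ4}. Modularity makes it possible to lift cusp forms to cycles, and one expects the intersection numbers of these lifts to be higher derivatives of $L$-functions. The usual route to such a formula has two obstacles: neither the stacks nor the cycles are proper, and the higher Siegel--Weil formula is needed for singular Fourier coefficients of all coranks.

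In this paper we prove the formula by a different route, which meets neither obstacle.

\subsection{Higher theta lifts}

Let $X'\to X$ be a double cover, possibly ramified, of smooth projective geometrically connected curves over $k=\mathbf F_q$, with $q$ odd. Let $F'/F$ be the extension of function fields, $c$ its involution and $\eta$ its quadratic character. Put $n=2m$. Let $V$ be any Hermitian space of dimension $n$ over $F'$, and let $W$ be the split skew-Hermitian space of dimension $n$. The groups $G=U(V)$ and $H=U(W)$ act on $\cS(V(\A)^m)$ by the Weil representation $\omega$, formed with an additive character $\psi$ and trivial splitting characters. We fix any prime $\ell\nmid q$ and identify $\Ql$ with $\mathbf C$.

Let $\pi$ be a tempered cuspidal automorphic representation of $H(\A)$. V.~Lafforgue \cite{VL} attaches to it a conjugate-symplectic local system $\sigma$ of rank $n$ on an open subset of $X'$. We assume the following throughout.

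\begin{hyp}\label{hyp}
The local system $\sigma$ is irreducible, and the derived group of its geometric monodromy group contains an element without the eigenvalue $1$.
\end{hyp}

The second condition holds if the geometric monodromy group contains $\mathrm{Sp}_n$, or $\mathrm{SO}_n$ with $n\geq4$. Both conditions hold if the local monodromy at some place is regular unipotent, because the monodromy group then contains a principal $\mathrm{SL}_2$, whose center acts by $-1$.

Write $\rho=\sigma(1/2)$. It is pure of weight $-1$ by \cite{LLaf}. Let $M=H^1(X'_{\kb},j_*\rho)$, with its geometric Frobenius $\Fr$, and let $N=\dim M$. Put
\[
L(s,\pi)=\det(1-q^{1/2-s}\Fr\mid M),\qquad \mathcal L(s)=q^{Ns/2}L(s+\tfrac12,\pi),\qquad \Sel=M^{\Fr=1}.
\]
Thus $L(s,\pi)$ is the complete standard $L$-function, and $\Sel$ is the Bloch--Kato Selmer group of $\rho$.

Let $K\subset G(\A)$ be a level and let $r$ be even. The stack $\Sht^r$ of Hermitian shtukas with level $K$ and $r$ legs is smooth of dimension $nr$. Each $K$-invariant $\phi\in\cS(V(\A)^m)$ defines a special cycle $Z^r(\phi)$ of the middle dimension $mr$ (\S\ref{sec:cycles}). In \S\ref{sec:coh} we determine the $\sigma$- and $\sigma^\vee$-isotypic parts of the compactly supported cohomology. Modulo the kernel of the intersection pairing, they are $M^{\ot r}\ot\fA$ and $M^{\ot r}\ot\fA'$, where $\fA$ and $\fA'$ are dual spaces of cusp forms on $G$. So $Z^r(\phi)$ has a well-defined isotypic component $Z^r(\phi)_\sigma\in M^{\ot r}\ot\fA'$. As in \cite{YZ,Wan}, intersection numbers are taken between isotypic components.

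The function $g\mapsto Z^r(\omega(g)\phi)_\sigma$ is the isotypic component of the higher theta series. We shall see that it is left $H(F)$-invariant at every level. For $\varphi\in\pi$, the \emph{higher theta lift} is
\[
\Theta^r(\varphi,\phi)=\int_{H(F)\backslash H(\A)}\varphi(g)\,Z^r(\omega(g)\phi)_\sigma\,dg.
\]
For $\varphi'\in\pi^\vee$ and $\phi'\in\omega^\vee$ we define $\Theta^r(\varphi',\phi')\in M^{\ot r}\ot\fA$ in the same way. We write $(\ ,\ )$ for the intersection number multiplied by the Tamagawa volume $\vol(K)$. This normalization is independent of $K$.

\subsection{Main results}

\subsubsection{The inner product formula}
Let $S$ be a finite non-empty set of places of $F$ outside which all the data are unramified. Put $b(s)=\prod_{i=1}^nL(2s+i,\eta^i)$ and
\[
\mathfrak Z_S=\int_{H(F_S)}\langle\omega(g)\phi_S,\phi'_S\rangle\,\langle\pi(g)\varphi,\varphi'\rangle\,dg,
\qquad
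\mathfrak Z^\natural=\frac{\mathfrak Z_S}{b^S(0)\,L_S(\frac12,\pi)}.
\]
The integral converges because $\pi$ is tempered; the estimate of \cite[Lemma 7.2]{Yam} does not depend on the characteristic. The number $\mathfrak Z^\natural$ is independent of $S$. It is the constant in the Rallis inner product formula.

\begin{thm}\label{thm:main}
For every even $r\geq0$,
\[
\bigl(\Theta^r(\varphi,\phi),\Theta^r(\varphi',\phi')\bigr)
=\mathfrak Z^\natural\cdot\frac1{(\log q)^r}\Bigl(\frac d{ds}\Bigr)^r\Big|_{s=0}\mathcal L(s).
\]
\end{thm}

\subsubsection{The Selmer rank}

\begin{thm}\label{thm:selmer}
Let $d=\dim\Sel$.
\begin{enumerate}
\item If $d$ is odd, then $\Theta^r(\varphi,\phi)=0$ for all even $r$.
\item If $d$ is even, then $\Theta^r(\varphi,\phi)=0$ for $r<d$, and $\Theta^d(\varphi,\phi)$ lies in $(\wedge^d\Sel)\ot\fA'$. It is non-zero provided that $\mathfrak Z^\natural\ne0$ for some $\varphi'$ and $\phi'$.
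\end{enumerate}
\end{thm}

Thus the non-vanishing of the lifts detects the Selmer rank, and the non-vanishing of their intersection numbers detects the analytic rank. Theorem \ref{thm:selmer} does not assume that $\Fr$ is semisimple.

\subsubsection{The unramified case}
Suppose that $X'/X$ is \'etale, that $\Sht^r$ is the stack $\Sht^r_{U(n)}$ of \cite{FYZ2}, and that $\pi$ is everywhere unramified. Take spherical $\varphi,\varphi'$, and let $\phi=\phi'$ be the characteristic function of the self-dual lattice. Let $g_X$ be the genus of $X$. Then $Z^r(\omega(g)\phi)$ is $q^{n(g_X-1)}$ times the series $\wt Z^r_m(g)$ of \cite{FYZ2}, for the trivial character and the trivial similitude bundle. We have $\mathfrak Z^\natural=\langle\varphi,\varphi'\rangle/b(0)$ and $\vol(K)=q^{-n^2(g_X-1)}/b(0)$. Theorem \ref{thm:main} becomes the following statement.

\begin{cor}
In the unramified case, with $\vol H(\widehat\cO)=1$, the intersection number of $\Theta^r(\varphi,\phi)$ and $\Theta^r(\varphi',\phi')$ is
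\[
q^{n^2(g_X-1)}\,\frac{\langle\varphi,\varphi'\rangle}{(\log q)^r}\Bigl(\frac d{ds}\Bigr)^r\Big|_{s=0}\Bigl(q^{n(2g_X-2)s}L(s+\tfrac12,\pi)\Bigr).
\]
\end{cor}

This agrees with what doubling predicts from the higher Siegel--Weil formula of \cite{FYZ1}, which we do not use. For even $n$, the stacks of \cite{FYZ2} are empty when $r$ is odd. In ramified situations one can also form shtukas with an odd number of legs, attached to incoherent Hermitian spaces. Our method does not reach these.

\subsubsection{Earlier work}
The higher Siegel--Weil formula was proved for non-singular coefficients in \cite{FYZ1} and for corank one in \cite{FHM}. Chen and Howard \cite{CH} obtained a formula of Gross--Zagier type from it in a low-dimensional case. Higher Gross--Zagier formulas for $\mathrm{PGL}_2$ are proved in \cite{YZ,YZ2,Bie}. Liu and Wang \cite{LW} and Wang \cite{Wan} treat Rankin--Selberg cycles for $\GL_n\times\GL_{n-1}$, without level structure, using geometric Langlands theory for split groups.

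\subsection{Some remarks on the method}

Liu and Wang \cite{LW} discovered that special cycles with different numbers of legs are tied together by Clifford relations; see \cite{Liu} for a general result for split groups. We prove such relations for our cycles by computing with a Mukai flop. When $L(\frac12,\pi)\ne0$, they express every $\Theta^r$ in terms of $\Theta^0$, and Theorem \ref{thm:main} follows from the Rallis formula. When $L(\frac12,\pi)=0$, which is the case of arithmetic interest, they determine the lifts only up to a factor that could be zero.

To find this factor we deform $\pi$. We twist it by characters of order $\ell^k$, ramified at an auxiliary prime of Taylor--Wiles type \cite{TW}. The prime is chosen to make a pairing of Mazur--Tate type \cite{MT} on $\Sel$ non-degenerate, which forces almost all of the twists to have non-zero central value. We formulate an identity whose two sides are integral in the twisting character. It holds for the twists with non-zero central value, so it holds for $\pi$ modulo $\ell^{k-C}$. We then let $k$ tend to infinity. If $\sigma$ is self-dual the pairing can be degenerate, and we run the congruence argument a second time.

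\subsection{Notation}

Put $U=X\setminus S$, and let $U'\subset X'$ be its preimage. We enlarge $S$ whenever convenient. Cohomology of stacks is taken over $\kb$. We write $\rho'=\rho^\vee(1)$, which is isomorphic to $c^*\rho$. Replacing $\sigma$ by $c^*\sigma$ changes neither $M$ nor $L(s,\pi)$. Measures on $H(\A)$ give volume $1$ to the hyperspecial subgroups outside $S$, and measures on $V(F_v)^m$ are self-dual. We write $[G]=G(F)\backslash G(\A)$, with the Tamagawa measure. In Part 2 the letter $k$ also denotes the depth of a congruence.

\part{Cycles and cohomology}

\section{Special cycles with level structure}\label{sec:cycles}

\subsection{Definitions}

Fix a parahoric model of $G$ over $X$. It acts on a vector bundle $\cF_\circ$ on $X'$ with generic fiber $V$, which we may take to be self-dual over $U$. Let $K$ be a principal congruence subgroup with level supported on $S$, and let $\Bun$ be the stack of torsors with this level structure. Each point of $\Bun$ has an underlying vector bundle $\cF$ on $X'$.

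The stack $\Hk^1$ classifies a point $x\in U'$ and a modification $\cF_0\supset\cF^\flat\subset\cF_1$, whose two quotients have length one and lie at $x$ and $cx$. The stack $\Sht^r$ classifies chains of $r$ such modifications together with an isomorphism $\cF_r\cong{}^\tau\cF_0$. It is a Deligne--Mumford stack, smooth of relative dimension $(n-1)r$ over $U'^r$. By the Hasse principle, $\Sht^0=[G]/K$.

Let $\phi=\phi_S\ot\phi^S_\circ$ be $K$-invariant, where $\phi_\circ$ is the characteristic function of the lattice $\cF_\circ^m$. Choose a divisor $D$ over $S$ such that $\phi$ is supported in $\cF_\circ(D)^m$. Let $\cZ^r_D\to\Sht^r$ classify $m$-tuples $s$ of sections of $\cF_0(D)$ that are regular in every $\cF_i(D)$ and fixed by Frobenius. This map is finite \cite[Proposition 7.5]{FYZ1}. Since the legs avoid $S$, Lang's theorem turns $s$ into an element of $V(F_S)^m$, well defined modulo $K$. Hence $\phi_S(s)$ is a locally constant function on $\cZ^r_D$.

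Over a quasi-compact open substack, take $D$ so large that the relevant $H^1$ vanish. Then
\[
A_i=H^0(\cF_i(D))^m,\qquad A_i^\flat=H^0(\cF_i^\flat(D))^m
\]
are vector bundles, and $A_i^\flat$ has corank $m$ in $A_{i-1}$ and in $A_i$. On the total space $\mathcal A$ of $\bigoplus_{i=1}^rA_i^\flat$, the stack $\cZ^r_D$ is the zero locus of the section
\[
\varsigma=(s_1-s_2,\ \dots,\ s_{r-1}-s_r,\ s_r-{}^\tau s_1)\quad\text{of}\quad\textstyle\bigoplus_{i=1}^rA_i.
\]
Let $[\cZ^r_D]$ be the localized top Chern class, of dimension $mr$. Equivalently, let $\mathcal M\to\Bun$ and $\mathcal Y\to\Hk^1$ be the total spaces of $A$ and $A^\flat$. Then $[\cZ^r_D]$ is the refined pullback of $[\mathcal Y^r]$ along the Frobenius-twisted diagonal $\mathcal M^r\to\mathcal M^{2r}$.

\begin{defn}
The cycle $Z^r(\phi)$ is the pushforward of $\phi_S(s)[\cZ^r_D]$ to $\Sht^r$.
\end{defn}

Enlarging $D$ adds variables and equations that form an \'etale Lang system. So $Z^r(\phi)$ is independent of $D$. For the same reason its formation commutes with Hecke correspondences at the places of $S$. For $r=0$ it is the theta function $\theta(h,\phi)=\sum_{x\in V^m}\phi(h^{-1}x)$. In the unramified case $[\cZ^r_D]$ is the derived fundamental class, so it is the class of Feng--Yun--Zhang by \cite[\S6.2]{FYZ2}.

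\subsection{Two relations}

We use three correspondences.
\begin{itemize}
\item The partial Frobenius $\Pi$ sends $(\cF_0,\dots,\cF_r)$ to $(\cF_1,\dots,\cF_r,{}^\tau\cF_1)$. It is a universal homeomorphism of degree $q^n$.
\item The correspondence $\Gamma_i$ is the closure of the graph of the birational involution that interchanges $x_i$ and $x_{i+1}$ and keeps every bundle except $\cF_i$.
\item The locus $\Exc_i\subset\Sht^r$ is defined by $x_{i+1}=cx_i$ and $\cF_{i+1}=\cF_{i-1}$. It is a $\PP^{n-1}$-bundle over $U'\times\Sht^{r-2}$, and so gives a correspondence from $\Sht^{r-2}$ to $\Sht^r$.
\end{itemize}

\begin{prop}\label{prop:rel}
We have
\[
\Pi_*Z^r(\phi)=q^mZ^r(\phi),\qquad
\Gamma_{i*}Z^r(\phi)=Z^r(\phi)+(-1)^{m-1}\Exc_{i*}Z^{r-2}(\phi).
\]
\end{prop}

\begin{proof}
Lift $\Pi$ to $\wt\Pi\colon\mathcal A\to\mathcal A$ by $(s_1,\dots,s_r)\mapsto(s_2,\dots,s_r,{}^\tau s_1)$. This map has degree $q^{n+\operatorname{rk}A^\flat}$ and preserves $\phi_S(s)$. The section $\wt\Pi^*\varsigma$ is obtained from $\varsigma$ by raising one block of equations to the $q^{\rm th}$ power. Hence $\wt\Pi^*[\cZ^r_D]=q^{\operatorname{rk}A}[\cZ^r_D]$, and so $\wt\Pi_*[\cZ^r_D]=q^{n-m}[\cZ^r_D]$. This is the first relation.

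For the second, consider the smooth stack of two-step modifications $\cF_0\dashrightarrow\cF_1\dashrightarrow\cF_2$ with a tuple $s\in H^0(\cF_0(D))^m$. Inside it let $Y=\mathcal Y\times_{\mathcal M}\mathcal Y$, and let $\Exc$ be the locus where $x_2=cx_1$ and $\cF_2=\cF_0$. Both are smooth of codimension $n$. We denote the same objects on the target of $\Gamma$ by $Y'$ and $\Exc'$. We claim that
\begin{equation}\label{eq:flop}
\Gamma_*[Y]=[Y']+(-1)^{m-1}[\Exc']
\end{equation}
as cycles on the locus where $s$ is regular in $\cF_2(D)$.

Away from $\Exc'$ we have $\cF_0\cap\cF_2\subset\cF_1$. So the locus in question is $Y'\cup\Exc'$. For dimension reasons \eqref{eq:flop} holds with some coefficient in front of $[\Exc']$, and we compute it at a generic point.

Locally the cover splits, and we may work with $\GL_n$ and a coordinate $z$. Near $\cF_2=\cF_0$ the composite modification is $1+A/(z-x)$, where $A=a\ot b$ has rank at most one. Its inverse is $1-A/(z-x')$, with $x'=x-\tr A$. The two orders of the legs give the two small resolutions of this cone, which remember the line $\bar b$ and the line $\bar a$ respectively. The tuple $s$ consists of $m$ vectors $u_j$ and $m$ covectors $w_j$. Evaluating these at $x$ and $x'$, we have
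\[
Y=\{\bar b(u_j)=0,\ w_j(a)=0\},\qquad Y'=\{b(u_j)=0,\ w_j(\bar a)=0\}.
\]
Here $\Gamma$ is the common blow-up. Its exceptional divisor $E$ has fibers $\PP^{n-1}\times\PP^{n-1}$, with hyperplane classes $h_1$ (for $\bar b$) and $h_2$ (for $\bar a$), and $E|_E=-h_1-h_2$. Let $B_j$ and $D_j$ be the divisors $\bar b(u_j)=0$ and $w_j(\bar a)=0$ on $\Gamma$. The pullbacks of $[Y]$ and $[Y']$ are
\[
\textstyle\prod_jB_j\prod_j(D_j+E)\qquad\text{and}\qquad\prod_j(B_j+E)\prod_jD_j.
\]
On expanding, we find that their difference is the class on $E$ given by the polynomial
\[
\frac{h_1^m(-h_1)^m-h_2^m(-h_2)^m}{-h_1-h_2}=(-1)^{m-1}\bigl(h_1^{n-1}-h_1^{n-2}h_2+\dots-h_2^{n-1}\bigr).
\]
Pushing forward to the second resolution extracts the coefficient of $h_1^{n-1}$. This proves \eqref{eq:flop}.

All the cycles in \eqref{eq:flop} map to $\mathcal M\times\mathcal M$. Multiply by the other $r-2$ copies of $\mathcal Y$ and take the refined pullback along the Frobenius-twisted diagonal. This operation commutes with $\Gamma_*$, and it turns $\Gamma$ into $\Gamma_i$, because the Hecke stacks and $\Gamma$ are locally trivial over $\Bun$. The function $\phi_S(s)$ does not involve $\cF_i$. The second relation follows.
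\end{proof}

\section{The isotypic part of the cohomology}\label{sec:coh}

\subsection{Recollections}

Let $p\colon\Sht^r\to U'^r$ be the leg map. Put $R_r=Rp_!\Ql(mr)[(n-1)r]$, and let $\cH^j_r$ be its cohomology sheaves. Let $\mathcal W$ be the Weil group of $U'$ at a base point $x$. Let $\T$ be the tensor product of the spherical Hecke algebras of $G$ at the places of $U$ that split in $X'$. We use the following results of V.~Lafforgue \cite[\S\S4--6, 10, 12]{VL} and Xue \cite[\S\S1, 4--6]{Xue}, which hold for non-split groups.

\begin{enumerate}
\item[(F1)] The sheaves $\cH^j_r$ are ind-lisse. Monodromy and the partial Frobenii define an action of $\mathcal W^r$ on their stalks. The geometric subgroup acts continuously and locally finitely.
\item[(F2)] The stalk at a point with $a$ legs at $x$ and $a'$ legs at $cx$ is the value at $\St^{\ot a}\ot\St^{\vee\ot a'}$ of a linear functor on representations of $\GL_n$. The $\Gamma_i$ act by permuting tensor factors. The Gysin map along $\Exc_i$ (\emph{creation}) and its transpose (\emph{annihilation}) are induced by the coevaluation and by minus the evaluation. They are equivariant for the diagonal action of $\mathcal W$ on the two legs.
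\item[(F3)] For $\gamma\in\mathcal W$, let $S_\gamma$ be the operator that creates a pair of legs, applies $\gamma$ to the first, and evaluates. The $S_\gamma$ commute with each other and with the operations above. Since $\wedge^{n+1}\St=0$, they form a pseudo-character of dimension $n$, and the action of $\mathcal W$ in each leg satisfies the corresponding polarized Cayley--Hamilton identity.
\item[(F4)] The algebra $\T$ acts on the complexes $R_r$, compatibly with these operations. On $\cH^j_r$, for a split place $w$ of $U'$, the coefficients of the characteristic polynomial of $\Frob_w$ under $S$ are the standard generators of the Hecke algebra at $w$. The normalization is $S_{\Frob_w}=q_w^{-m}T_w$.
\end{enumerate}

The signs in (F2) can be read off from the geometry. When two legs coincide, $\Gamma_i$ is the identity on the open Schubert cell, as the flip is on $\mathrm{Sym}^2\St$. The fiber $\PP^{n-1}$ of $\Exc_i$ has the cotangent bundle as its normal bundle in a fiber of $p$, so its self-intersection is $-n$.

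Let $\fm$ and $\fm'$ be the maximal ideals of $\T$ that correspond to $\rho$ and $\rho'$ under (F4). Let $\fA$ and $\fA'$ be the corresponding eigenspaces in $C_c([G]/K)$. We choose between $\sigma$ and $c^*\sigma$ so that the classical theta lifts of $\pi$ have the eigensystem $\fm'$; this is possible by \eqref{eq:GL} below. We call a $\T$-module \emph{negligible} if its localization at $\fm$ is zero.

\subsection{The structure theorem}

Fix isomorphisms $\delta\colon\Ql(1)\to(\rho\ot c^*\rho)^{\mathcal W}$ and $\delta'\colon\Ql(1)\to(\rho'\ot c^*\rho')^{\mathcal W}$, where the superscript means the unique subrepresentation isomorphic to $\Ql(1)$. We normalize them so that $\langle\delta,\delta'\rangle=-n$. Put $M_c=H^1_c(U'_{\kb},\rho)$ and $M'_c=H^1_c(U'_{\kb},\rho')$. The other compactly supported cohomology groups of $\rho$ and $\rho'$ vanish.

\begin{thm}\label{thm:coh}
The space $\fA$ consists of cusp forms. For even $r$, the sheaves $\cH_r^j$ with $j\ne0$ are negligible, and $\cH^0_r$ is the direct sum of $\rho^{\boxtimes r}\ot\fA$ and a negligible sheaf. On $\rho^{\boxtimes r}\ot\fA$, the group $\mathcal W^r$ acts through $\rho$, the $\Gamma_i$ act by flips, and creation is the insertion of $\delta$.
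\end{thm}

The argument follows ideas of Lafforgue and Zhu \cite{LZ}. Let $\fb$ be the ideal generated by the elements $S_\gamma-\tr\rho(\gamma)$ in the algebra $\mathfrak B$ generated by the $S_\gamma$.

\begin{lemma}\label{lem:nil}
Every element of $(\cH^j_r)_\fm$ is killed by a power of $\fb$.
\end{lemma}

\begin{proof}
Let $y$ lie in a stalk of $\cH^j_r$, and put $\mathfrak B_y=\mathfrak B/\mathrm{Ann}(y)$. Fix $\gamma_1\in\mathcal W$ of degree one. For each $i$, the elements $S_{\gamma_1^i\gamma}y$ with $\gamma$ geometric span a finite-dimensional space, by (F1). The pseudo-character identity gives a recurrence in $i$. So $\mathfrak B_y$ is finitely generated. It therefore suffices to show that a map from $\mathfrak B_y$ to an algebraically closed field $\Omega$ has kernel $\fb$, whenever its kernel contracts into $\fm$.

The image of $S$ is the trace of a semisimple representation $\varrho\colon\mathcal W\to\GL_n(\Omega)$. On the geometric subgroup the traces are continuous and lie in a finite-dimensional $\Ql$-space. Applied to the powers of an element, this shows that they lie in $\Ql$. By Clifford theory,
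\[
\varrho=\textstyle\bigoplus_i\varrho_i\ot t_i^{\deg},
\]
with $\varrho_i$ continuous and irreducible over $\Ql$, and $t_i\in\Omega^\times$. By (F4) the $t_i^{\pm1}$ are integral over $\T$. So they admit a specialization to $\Ql$ lying over $\fm$. The specialized representation has the same Frobenius polynomials as $\rho$ at split places, so it is $\rho$ by Chebotarev's theorem. Thus $\varrho=\rho\ot t^{\deg}$, with $t$ specializing to $1$. The product of the determinants of $\Frob_w$ and $\Frob_{cw}$ is a constant in $\T$. Hence $t$ is a root of unity, and $t=1$.
\end{proof}

By a \emph{family} we mean a collection $(\mathcal V_r)_{r\text{ even}}$ of subquotients of $\cH^j_r$, or of $(\cH^j_r)_\fm$, that inherits all the operations in (F1)--(F3).

\begin{lemma}\label{lem:fam}
If a family is killed by $\fb$, then $\mathcal V_r=\rho^{\boxtimes r}\ot\mathcal V_0$, with permutations acting by flips and creation by $\delta$.
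\end{lemma}

\begin{proof}
In each leg the group algebra of $\mathcal W$ acts through its Cayley--Hamilton quotient for $\tr\rho$. Since $\rho$ is irreducible, this quotient is $\End(\rho)$ \cite[Theorem 2.22]{Che}. So $\mathcal V_r=\rho^{\boxtimes r}\ot C_r$ for some vector spaces $C_r$. By Schur's lemma, permutations act by flips tensored with an action on $C_r$. Similarly, creation and annihilation induce maps $\alpha\colon C_r\to C_{r+2}$ and $\beta\colon C_{r+2}\to C_r$, which we may normalize so that $\beta\alpha=1$.

For $r>n$, the antisymmetrizer of the symmetric group $\mathfrak S_{n+1}$ kills $\rho^{\ot(n+1)}\ot C_r$. Now $\rho^{\ot(n+1)}$ contains every irreducible representation of $\mathfrak S_{n+1}$ except the sign. So $\mathfrak S_{n+1}$ acts trivially on $C_r$, and hence so do all permutations. As $\alpha$ is injective, the same is true for every $r$.

Annihilating one pair of legs commutes with creating another. The permutation that exchanges the two pairs acts trivially on $C_{r+4}$. Hence $\alpha\beta=\beta\alpha=1$.
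\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coh}]
The space $\cH^0_0=C_c([G]/K)$ is the direct sum of the finite-dimensional space of cusp forms and the span of the pseudo-Eisenstein series \cite[II.2]{MW}. On the series attached to a given cuspidal datum, $\T$ acts through a finite map to the ring of functions on the torus of unramified twists. Every point of this torus has a reducible parameter, by \cite{LLaf,VL} applied to the Levi subgroup. So the second summand is negligible.

The algebra $\T$ acts semisimply on cusp forms, and therefore $(\cH^0_0)_\fm=\fA$. On cusp forms the pseudo-character $S$ extends continuously to $\pi_1(U')$ \cite{VL}, so $\fb$ kills $\fA$ by Chebotarev's theorem.

Consider a family localized at $\fm$ whose term with $r=0$ vanishes. Its $\fb$-torsion is zero by Lemma \ref{lem:fam}, so the family is zero by Lemma \ref{lem:nil}. This applies to $(\cH^j_r)_\fm$ for $j\ne0$. By Lemma \ref{lem:fam}, the $\fb$-torsion of $\cH^0_r$ is $\rho^{\boxtimes r}\ot\fA$, and it injects into $(\cH^0_r)_\fm$. The cokernel is a localized family that vanishes for $r=0$, so it is zero.
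\end{proof}

An iterated extension of negligible modules and modules killed by $\fm$ splits canonically into an $\fm$-primary part and a negligible part. We apply this to the Leray spectral sequences for $\Hom(\rho^{\boxtimes r},R_r)$ and for $H^*_c(\Sht^r)$. For $f\in\fA$, the inclusion of $\rho^{\boxtimes r}\ot f$ in $\cH^0_r$ lifts to a unique $\fm$-primary morphism
\begin{equation}\label{eq:iota}
\iota_r(f)\colon\rho^{\boxtimes r}\to R_r .
\end{equation}
These morphisms identify $M_c^{\ot r}\ot\fA$ with the $\fm$-primary part of $H^{nr}_c(\Sht^r,\Ql(mr))$. The same holds for $\fm'$, with morphisms $\iota'_r$.

\subsection{The intersection pairing}

The pairing $(\ ,\ )$ on the fibers of $p$ is $\mathcal W^r$-equivariant. So on the isotypic parts it is the product of the canonical pairings $\rho\times\rho'\to\Ql(1)$ and a pairing on $\fA\times\fA'$. Each created pair of legs contributes the factor $-n=\langle\delta,\delta'\rangle$. Hence the pairing on $\fA\times\fA'$ is the Petersson pairing, and annihilation on $\rho^{\boxtimes r}\ot\fA$ is contraction with $\delta'$. Taking the Koszul sign into account, we obtain
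\begin{equation}\label{eq:pair}
\bigl(\iota_r(y_1\ot\dots\ot y_r\ot f),\ \iota'_r(y'_1\ot\dots\ot y'_r\ot f')\bigr)
=(-1)^{r(r-1)/2}\prod_i(y_i,y'_i)\cdot\langle f,f'\rangle ,
\end{equation}
where $(y,y')$ is the cup product on $M_c\times M'_c$.

View $\delta'$ as an isomorphism $c^*\rho\to\rho'$. It gives an isomorphism $\mathsf b\colon M_c\to M'_c$, by $y\mapsto\delta'(c^*y)$. Put
\[
B(y_1,y_2)=(y_1,\mathsf by_2).
\]
This form is $\Fr$-invariant, and it is symmetric because $\rho$ is conjugate-symplectic. Its radical is the kernel of $M_c\to M$, which has negative weights. Let $B'$ be the form on $M'_c$ defined in the same way by $\delta$. The normalization $\langle\delta,\delta'\rangle=-n$ says that the transpose of $\delta$ is $-\delta'^{-1}$. Therefore
\begin{equation}\label{eq:BB}
B'(\mathsf by_1,\mathsf by_2)=-B(y_1,y_2).
\end{equation}
From now on we identify $M'_c$ with $M_c$ by $\mathsf b$.

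\section{Kolyvagin systems}\label{sec:koly}

\subsection{Linear algebra}

The formalism of this subsection is a variant of that in \cite{LW}. Let $L$ be a finite-dimensional vector space in characteristic zero, with a symmetric form $\beta$ and an automorphism $\Fr$ that preserves $\beta$.

\begin{defn}
A \emph{Kolyvagin system} for $(L,\beta)$ is a collection of multilinear forms $z_r$ on $L^r$, for all $r\geq0$ of a fixed parity, such that
\begin{align*}
z_r(\dots,y,y',\dots)+z_r(\dots,y',y,\dots)&=\beta(y,y')\,z_{r-2}(\dots),\\
z_r(\Fr y_1,y_2,\dots,y_r)&=(-1)^{r-1}z_r(y_2,\dots,y_r,y_1).
\end{align*}
\end{defn}

Moving $y_1$ past the other entries, we find that
\begin{equation}\label{eq:rec}
z_r((1-\Fr)y_1,y_2,\dots,y_r)=\sum_{i=2}^r(-1)^i\beta(y_1,y_i)\,z_{r-2}(y_2,\dots,\widehat{y_i},\dots,y_r).
\end{equation}

Let $i_y$ denote contraction with $\beta(y,\cdot)$ on $\wedge^\bullet L$. Define operators
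\[
a(y)=y\wedge{}+\tfrac12i_y,\qquad a'(y)=y\wedge{}-\tfrac12i_y .
\]
They satisfy the Clifford relations for $\beta$ and $-\beta$ respectively, and each $a(y)$ anticommutes with each $a'(y')$. For tuples $\by$ and $\by'$ of lengths $r\equiv r'\pmod 2$, put
\[
P_L(\by;\by')=\str\bigl(a'(y'_{r'})\cdots a'(y'_1)\,a(y_r)\cdots a(y_1)\Fr\ \big|\ \wedge^\bullet L\bigr).
\]
By the cyclicity of the supertrace, $P_L$ is a Kolyvagin system for $\beta$ in $\by$ and for $-\beta$ in $\by'$. We have $P_L(\varnothing;\varnothing)=\det(1-\Fr)$. The definition of $P_L$ makes sense for a free module over any ring in which $2$ is invertible.

\begin{lemma}\label{lem:lin}
Let $z$ and $z'$ be Kolyvagin systems for $\beta$ and $-\beta$.
\begin{enumerate}
\item If $1-\Fr$ is invertible, an even system is determined by $z_0$. If $z$ and $z'$ are both even, then
\[
\det(1-\Fr)\,z_r(\by)\,z'_r(\by')=z_0z'_0\,P_L(\by;\by').
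\]
\item Let $J$ be the radical of $\beta$. Then $P_L=\det(1-\Fr\mid J)\,P_{L/J}$. If $1-\Fr$ is invertible on $J$, then $z$ factors through $L/J$.
\item Suppose that $\beta$ is non-degenerate, and put $d=\dim L^{\Fr=1}$. If $z\ne0$, then its first non-zero term is $z_d$, and $z_d$ generates $\wedge^d(L^{\Fr=1})$ under the identification $L^\vee=L$. Moreover $P_L$ is not identically zero for $r=r'=d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:rec} we have $z_r=z_0\,w_r$ and $z'_r=z'_0\,w'_r$ for universal forms $w_r$ and $w'_r$. Applying this to $P_L$ in each variable gives $P_L=\det(1-\Fr)\,w_r\ot w'_r$.

(2) The operators preserve the filtration of $\wedge^\bullet L$ whose graded pieces are $\wedge^iJ\ot\wedge^\bullet(L/J)$. This gives the first claim. The second follows from \eqref{eq:rec}, after moving an entry from $J$ to the front.

(3) Let $z_r$ be the first non-zero term. It is alternating, and by \eqref{eq:rec} it factors through $L/(1-\Fr)L$. Apply \eqref{eq:rec} to $z_{r+2}$ with $y_1\in L^{\Fr=1}$. We obtain $\beta(y_1,\cdot)\wedge z_r=0$. The forms $\beta(y_1,\cdot)$ exhaust the dual of $L/(1-\Fr)L$, so $z_r$ is a form of top degree on this quotient.

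Finally, the $a(y)$ and $a'(y)$ generate $\End(\wedge^\bullet L)$. So $P_L$ is non-zero for some $r$ and $r'$. Apply what we have just proved in each variable.
\end{proof}

\subsection{The systems of special cycles}

Put $\epsilon=(-1)^m$. For $\by\in M_c^r$, $f\in\fA$ and $f'\in\fA'$, define
\[
z_r(\phi;\by,f)=\vol(K)\int_{Z^r(\phi)}\iota_r(\by\ot f),\qquad
z'_r(\phi';\by,f')=\vol(K)\int_{Z^r(\phi')}\iota'_r(\by\ot f').
\]

\begin{prop}\label{prop:koly}
The forms $z_r$ and $z'_r$ are even Kolyvagin systems for $\epsilon B$ and $-\epsilon B$ respectively. They factor through $M$.
\end{prop}

\begin{proof}
We evaluate the relations of Proposition \ref{prop:rel} on $\iota_r(\by\ot f)$, using Theorem \ref{thm:coh}. The $y_i$ have odd degree. So $\Gamma_i^*$ interchanges $y_i$ and $y_{i+1}$ with the sign $-1$. Likewise $q^{-m}\Pi^*$ sends $y_2\ot\dots\ot y_r\ot y_1$ to $-\Fr y_1\ot y_2\ot\dots\ot y_r$. Integration over $\Exc_{i*}Z^{r-2}(\phi)$ gives $B(y_i,y_{i+1})z_{r-2}$. These are the two axioms for $z$. For $z'$ we use \eqref{eq:BB} in addition. The last claim is Lemma \ref{lem:lin}(2).
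\end{proof}

By \eqref{eq:pair}, the form $z_r(\phi)$ is represented by a unique element of $M^{\ot r}\ot\fA'$. This element is $Z^r(\phi)_\sigma$. It does not change when $S$ is enlarged or $K$ is shrunk.

Let $K_H\subset H(\A)$ be an open compact subgroup, hyperspecial outside $S$, that fixes $\varphi,\varphi',\phi,\phi'$. The cusp form $\varphi$ is supported on finitely many double cosets $H(F)g_iK_H$. After enlarging $S$ we may take all $g_i$ in $H(F_S)$. Put
\[
\wt\phi=\sum_i\vol\bigl(H(F)\backslash H(F)g_iK_H\bigr)\,\varphi(g_i)\,\omega(g_i)\phi ,
\]
and define $\wt\phi'$ in the same way. Let $(f_\alpha)$ and $(f'_\alpha)$ be dual bases of $\fA$ and $\fA'$. In Part 2 we prove the following theorem, in which $P_M$ is formed with $\beta=\epsilon B$.

\begin{thm}\label{thm:tensor}
Let $r$ be even.
\begin{enumerate}
\item For $\gamma\in H(F)$ we have $z_r(\omega(\gamma)\phi)=z_r(\phi)$, and similarly for $z'_r$.
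\item For $\by,\by'\in M^r$ we have
\[
\sum_\alpha z_r(\wt\phi;\by,f_\alpha)\,z'_r(\wt\phi';\by',f'_\alpha)=\mathfrak Z^\natural\,P_M(\by;\by').
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:selmer} assuming Theorem \ref{thm:tensor}]
By (1), the lift $\Theta^r(\varphi,\phi)$ is defined and equals $Z^r(\wt\phi)_\sigma$. Theorem \ref{thm:selmer} now follows from (2), Proposition \ref{prop:koly} and Lemma \ref{lem:lin}(3).

Let $e_1,\dots,e_N$ be an orthonormal basis of $M$ for $B$. By \eqref{eq:pair} and (2), the intersection number in Theorem \ref{thm:main} is
\[
(-1)^{r(r-1)/2}\,\mathfrak Z^\natural\sum_{i_1,\dots,i_r}P_M(e_{i_1},\dots,e_{i_r};e_{i_1},\dots,e_{i_r})
=\mathfrak Z^\natural\str\Bigl(\Bigl(\sum_ia'(e_i)a(e_i)\Bigr)^r\Fr\Bigr).
\]
The operator $\sum_ia'(e_i)a(e_i)$ acts on $\wedge^jM$ by the scalar $\epsilon(j-N/2)$. Since $r$ is even, the supertrace is
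\[
\sum_j(-1)^j\tr(\Fr\mid\wedge^jM)\,(N/2-j)^r .
\]
This equals $(\log q)^{-r}\mathcal L^{(r)}(0)$, because $\mathcal L(s)=\sum_j(-1)^j\tr(\Fr\mid\wedge^jM)\,q^{(N/2-j)s}$.
\end{proof}

\part{From central values to higher derivatives}

\section{The Rallis inner product formula}

We need the case $r=0$ over function fields. We include a proof, using test functions with regular support as in \cite{LL}.

Let $v$ be a place that splits into $w$ and $cw$. A partial Fourier transform identifies $\omega_v$ with the space of Schwartz functions on $\Hom(W_w,V_w)\cong\Mat_n(F_v)$, on which the action is
\begin{equation}\label{eq:GL}
\omega(g,h)\Phi(X)=|\det g|^m\,|\det h|^{-m}\,\Phi(h^{-1}Xg).
\end{equation}
This transform respects the pairing between $\omega$ and $\omega^\vee$. For $v\notin S$ it takes $\phi_\circ$ to the characteristic function of $\Mat_n(\cO_v)$. It follows that the classical lift $\theta(\varphi,\phi)=\theta(\cdot,\wt\phi)$ is an eigenfunction of $\T$. It is orthogonal to all pseudo-Eisenstein series by the proof of Theorem \ref{thm:coh}, so it is a cusp form and lies in $\fA'$.

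\begin{prop}\label{prop:rallis}
We have
\[
\int_{[G]}\theta(\varphi,\phi)\,\theta(\varphi',\phi')\,dh=\frac{\mathfrak Z_S}{b^S(0)}\,L^S(\tfrac12,\pi).
\]
\end{prop}

\begin{proof}
Let $H^\square=U(W\oplus W^-)$. Its Weil representation on $\cS(V(\A)^n)$ restricts to $\omega\ot\omega^\vee$ on $H\times H$. Let $E(g,\Phi)$ be the value at $s=0$ of the Siegel Eisenstein series attached to the section $g\mapsto\omega(g)\Phi(0)$. We use the basic identity and the unramified computation of the doubling method \cite{GPSR,Li}; see \cite{Kak} for positive characteristic. They say that the right side of the proposition is the integral of $E(\cdot,\Phi)$ against $\varphi\ot\varphi'$, where $\Phi$ corresponds to $\phi\ot\phi'$. Thus both sides are $G(\A)$-invariant linear functionals of $\Phi\in\cS(V(\A)^n)$.

Fix a split place $v$. Suppose first that $\Phi_v$ is supported on tuples with non-singular Gram matrix. Then $\theta(h,\Phi)$ is a finite sum over non-singular Gram matrices $T$. The tuples with a given Gram matrix $T$ form either the empty set or a $G$-torsor. So $\theta(\cdot,\Phi)$ has compact support on $[G]$, and its integral is a sum of orbital integrals.

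The $T^{\rm th}$ Fourier coefficient of $E(1,\Phi)$, as a distribution in $\Phi_v$, is supported on tuples with Gram matrix $T$. So it vanishes for singular $T$. For non-singular $T$ it is the regularized product of the local Whittaker integrals. Up to Weil indices, whose product is $1$, these are the local orbital integrals for the gauge form. By the Hasse principle we conclude that
\begin{equation}\label{eq:SW}
\int_{[G]}\theta(h,\Phi)\,dh=E(1,\Phi).
\end{equation}

Both sides of \eqref{eq:SW} are invariant under $H^\square(F)$, which is dense in $H^\square(F_v)$. So the compactness of the support and the identity \eqref{eq:SW} persist for $\Phi_v$ in the $H^\square(F_v)$-module $\cS^{\rm reg}$ generated by the functions above. Hence our two functionals agree when $\Phi_v\in\cS^{\rm reg}$.

It remains to show that $\cS^{\rm reg}$ surjects onto the $G(F_v)$-coinvariants of $\cS(V(F_v)^n)$. Its image is non-zero, so it is enough to prove that the coinvariants are irreducible. Use the model on $\Mat_{n\times2n}(F_v)$ analogous to \eqref{eq:GL}, in which $G(F_v)$ acts with the twist $|\det|^{-n}$. The stabilizer of a matrix of rank $i<n$ has modulus character $|\det|^{\pm i}$, so the stratum of rank $i$ has no coinvariants. The coinvariants of the stratum of rank $n$ form a representation of $\GL_{2n}(F_v)$ induced from a unitary character of a parabolic subgroup. Such a representation is irreducible \cite{Zel}.
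\end{proof}

\section{Auxiliary primes}\label{sec:aux}

Let $E/\mathbf Q_\ell$ be a finite extension that contains the $p^{\rm th}$ roots of unity, where $p$ is the characteristic, and over which all our data are defined. Let $O$ be its ring of integers, and let $T\subset\rho$ be a stable lattice. From now on, \emph{bounded} means bounded independently of the depth $k$ introduced below, and $C$ denotes a bounded constant.

\subsection{Statement}

\begin{defn}
An \emph{auxiliary datum of depth $k$} is a pair $(w,\lambda)$. Here $w$ is a place of $U'$ that is split over a place $v$ of $U$, and $\lambda\colon\pi_1(U'\setminus w)\to\Z/\ell^k$ is a character that is trivial on the decomposition groups above $S$. We require the restriction of $\lambda$ to the inertia group at $w$ to be $\#\Pic(U')$ times a surjection.
\end{defn}

By class field theory, such a $\lambda$ exists if $q_w\equiv1\pmod{\ell^k}$ and every unit on $U'$ is an $\ell^k$-th power modulo $w$.

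Put $\Lambda=O[\Z/\ell^k]=O[t]/((1+t)^{\ell^k}-1)$, and regard $\lambda$ as a $\Lambda$-local system of rank one. Let $j\colon U'_v=U'\setminus\{w,cw\}\to U'$ be the inclusion. Define
\[
\xi=c^*\lambda\ot\lambda^{-1},\qquad L_\Lambda=H^1(U'_{\kb},\,j_!(T\ot\xi)),\qquad D_k=\det(1-\Fr\mid L_\Lambda).
\]
The sheaf $j_!(T\ot\xi)$ has no $H^0$, and it has no $H^2$ because $U'$ is affine. The same is true after any base change of $\Lambda$. So $L_\Lambda$ is free over $\Lambda$ and commutes with base change. Finally put
\[
e_v=\det(1-\Frob_w\mid\rho)\,\det(1-\Frob_{cw}\mid\rho)=L_v(\tfrac12,\pi)^{-1}.
\]

\begin{prop}\label{prop:aux}
There are auxiliary data of arbitrarily large depth $k$ for which $e_v$ has bounded valuation. If $\rho\not\cong\rho'$ and $d=\dim\Sel$ is even, we can also arrange that $D_k$ lifts to a polynomial $t^df_k(t)\in O[t]$ such that $f_k(0)$ has bounded valuation.
\end{prop}

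The first assertion is immediate. By Hypothesis \ref{hyp} there is a product $\tau$ of commutators in $\pi_1(U'_{\kb})$ with $\det(1-\rho(\tau))\ne0$. It acts trivially on roots of unity and on all $\ell$-power roots of units. By Chebotarev's theorem we may take $\Frob_w$ as close to $\tau$ in $\pi_1(U)$ as we like. For the second assertion we adjust $\tau$.

\subsection{A height pairing}

By weights, the local cohomology of $\rho$ at the places above $S$ vanishes, and $\Sel=H^1(U',\rho)$. Choose cocycles $t_1,\dots,t_d$ that represent a basis of this group. Fix $\jmath\in\pi_1(U_{\kb})\setminus\pi_1(U'_{\kb})$, and write $\gamma^\jmath=\jmath\gamma\jmath^{-1}$. The conjugate duality of $\rho$ is a pairing $\langle\ ,\ \rangle$ with values in $E(1)$ that satisfies
\[
\langle\gamma x,\gamma^\jmath y\rangle=\gamma\langle x,y\rangle,\qquad\langle y,\jmath^2x\rangle=-\langle x,y\rangle .
\]
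The cocycles $t'_b(\gamma)=t_b(\gamma^\jmath)$ represent a basis of $H^1(U',\rho')$.

The group $\Pic(U')$ is finite, so $H^2(U',E(1))$ embeds in the sum of the local cohomology groups above $S$. Therefore $t_a\cup t'_b=d\mu_{ab}$ for continuous cochains $\mu_{ab}$. Define $d\times d$ matrices
\[
\mathsf c(\gamma)=\Bigl(\mu_{ab}(\gamma)-\bigl\langle(\gamma-1)^{-1}t_a(\gamma),\,t'_b(\gamma)\bigr\rangle\Bigr)_{a,b},\qquad
\mathsf C(\gamma)=\mathsf c(\gamma)-\mathsf c(\gamma^\jmath).
\]
The function $\mathsf C$ is defined and continuous on the open set where $\gamma-1$ and $\gamma^\jmath-1$ are invertible on $\rho$.

\begin{lemma}\label{lem:heis}
If $\rho\not\cong\rho'$ and $d$ is even, we can choose $\tau$ as above with $\det\mathsf C(\tau)\ne0$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the kernel of $\rho$ on $\pi_1(U'_{\kb})$. The geometric monodromy group has semisimple Lie algebra \cite[1.3.9]{Del}, and $\rho$ has no geometric invariants. So $H^1(\pi_1(U')/\Gamma_0,\rho)=0$, and likewise for $\rho'$. Hence the $t_a$ remain linearly independent on $\Gamma_0$, and so do the $t'_b$. Since $\rho$ and $\rho'$ are non-isomorphic and absolutely irreducible, the vectors $(t_a(u),t'_b(u))_{a,b}$ with $u\in\Gamma_0$ span $\rho^d\oplus\rho'^d$.

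Let $\kappa$ be a product of commutators in $\Gamma_0$. It is killed by $\rho$, by the $t_a$ and by the $t'_b$. So $\mu(\kappa)$ is additive in $\kappa$, and
\[
\mathsf C(\tau\kappa)=\mathsf C(\tau)+\mu(\kappa)-\mu(\kappa^\jmath).
\]
For $\kappa=[u_1,u_2]$, the coboundary relation gives
\[
\mu_{ab}(\kappa)=\langle t_a(u_2),t'_b(u_1)\rangle-\langle t_a(u_1),t'_b(u_2)\rangle .
\]
By bilinearity, these matrices span the space of all $d\times d$ matrices. Since $t_b(\jmath^2u\jmath^{-2})=\jmath^2t_b(u)$ for $u\in\Gamma_0$, the same formula shows that $\mu(\kappa^\jmath)$ is the transpose of $\mu(\kappa)$.

The increments $\mu(\kappa)-\mu(\kappa^\jmath)$ therefore form a Zariski dense subgroup of the space of alternating matrices. As $d$ is even, the polynomial $A\mapsto\det(\mathsf C(\tau)+A)$ is non-zero on that space. We replace $\tau$ by a suitable $\tau\kappa$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:aux}]
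Take $\Frob_w$ close to the element $\tau$ of Lemma \ref{lem:heis}. Then $e_v$ and $\det\mathsf C(\Frob_w)$ have bounded valuation, and the entries of $\mathsf C(\Frob_w)$ have bounded denominators.

Lift the matrix of $1-\Fr$ on $L_\Lambda$ to a matrix $A_0+tA_1+\cdots$ over $O[t]$. The kernel and cokernel of $A_0$ are the arithmetic cohomology groups $H^1(U',j_!T)$ and $H^2(U',j_!T)$. They differ from $H^1(U',T)$ and $H^2(U',T)$ by groups of bounded order, because $e_v$ has bounded valuation. So $A_0$ has corank $d$, and its cokernel has bounded torsion. Putting $A_0$ in Smith normal form, we find
\[
\det(A_0+tA_1+\cdots)=t^df_k(t),\qquad f_k(0)=(\text{product of the non-zero elementary divisors})\cdot\det\bar A_1 .
\]
Here $\bar A_1$ is the map from $\ker A_0$ to $\operatorname{coker}(A_0)/\text{torsion}$ induced by $A_1$. It remains to bound the valuation of $\det\bar A_1$.

Modulo $\ell^k$ and up to sign, $\bar A_1$ is the cup product with the class $\nu=c^*\lambda-\lambda\in H^1(U'_v,\Z/\ell^k)$. After multiplying by bounded powers of $\ell$, we may assume that the cochains are integral, that $t_a$ lifts to $H^1(U',j_!T)$, and that $t'_b$ lifts to an integral class with compact support at $S$. The product $t_a\cup t'_b$ then lies in $H^2_c(U'_v,O(1))$. The cochain $\mu_{ab}$ exhibits it as the boundary of local classes in the groups $H^1(F'_u,O(1))$, for $u\notin U'_v$.

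At $w$ the cocycle $t_a$ is the coboundary of $(\Frob_w-1)^{-1}t_a(\Frob_w)$. So the local class at $w$ is the unramified class whose value on Frobenius is $\mathsf c(\Frob_w)_{ab}$. The class at $cw$ is described in the same way, with $\Frob_{cw}=\Frob_w^\jmath$. Now $\nu$ is locally trivial above $S$, and its tame residues at $w$ and $cw$ are opposite. Summing the local invariants, we obtain
\[
\Bigl(\int\nu\cup t_a\cup t'_b\Bigr)_{a,b}\equiv(\text{unit})\cdot\#\Pic(U')\cdot\mathsf C(\Frob_w)\pmod{\ell^k},
\]
up to the bounded rescalings. The matrix on the left is obtained from $\bar A_1$ by multiplying on both sides by integral matrices. For large $k$, the valuation of $\det\bar A_1$ is therefore bounded.
\end{proof}

\subsection{Two congruences}

For a character $\chi$ of $\Z/\ell^k$ and $x\in\Lambda[1/\ell]$, write $x(\chi)$ for the specialization.

\begin{cor}\label{cor:cong}
Let $x_k\in\ell^{-C}\Lambda$ be a sequence of elements. Then $x_k(1)\to0$ as $k\to\infty$ in each of the following cases.
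\begin{enumerate}
\item The data are as in the second assertion of Proposition \ref{prop:aux}, and $x_k(\chi)=0$ whenever $D_k(\chi)\ne0$.
\item We have $x_k(\chi)=0$ for all $\chi$ of order greater than $\ell^C$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $\omega_i=(1+t)^{\ell^i}-1$, and lift $\ell^Cx_k$ to $\wt x\in O[t]$. In case (1) we have $D_kx_k=0$. So the monic polynomial $\omega_k/t$ divides $f_k\wt x$, and $\ell^k$ divides $f_k(0)\wt x(0)$. In case (2) the polynomial $\omega_k/\omega_C$ divides $\wt x$, so $\ell^{k-C}$ divides $\wt x(0)$.
\end{proof}

\section{Proof of Theorem \ref{thm:tensor}}

Fix $r$, and let $(w,\lambda)$ be an auxiliary datum for which $e_v$ has bounded valuation. We construct $\Lambda$-adic versions of the two sides of Theorem \ref{thm:tensor}(2), with bounded denominators.

\subsection{Twisting}

Let $K(v)\subset K$ be the principal congruence subgroup at $v$, and restrict the legs to $U'_v$. On the corresponding stack of shtukas, the line bundles $\mathcal N_i=\det\cF_i\ot\det\cF_\circ^{-1}$ are trivialized at $w$. They satisfy $\mathcal N_i=\mathcal N_{i-1}(cx_i-x_i)$ and $\mathcal N_r={}^\tau\mathcal N_0$.

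Geometric class field theory extends $\lambda$ to a multiplicative local system on the Picard stack of line bundles trivialized at $w$. Its fibers at $\mathcal N_0$ and $\mathcal N_r$ can be compared in two ways, by multiplicativity and by the Frobenius structure. The comparison gives an isomorphism
\[
\varepsilon_r\colon p^*\xi^{\boxtimes r}\xrightarrow{\ \sim\ }\Lambda .
\]
By construction the $\varepsilon_r$ are compatible with $\Pi$, $\Gamma_i$ and $\Exc_i$. The function $\varepsilon_0$ has the form $\lambda_1\circ\det$, where $\lambda_1$ is an automorphic character of $U(1)(\A)$ with values in $\Lambda^\times$. It is trivial at $S$ and unramified outside $v$. The group $K/K(v)$ acts on every $\varepsilon_r$ through $\lambda_1\circ\det$.

Let $\chi$ be a character of $\Z/\ell^k$, and put $\rho_\chi=\rho\ot\xi(\chi)$. It again satisfies Hypothesis \ref{hyp}. For $f\in\fA$, put $f_\chi=f\cdot\varepsilon_0(\chi)$. The compatibilities of $\varepsilon_r$ show that $\rho_\chi$ is the local system attached to $f_\chi$, and that the morphism \eqref{eq:iota} for $f_\chi$ is
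\begin{equation}\label{eq:twist}
\iota_r(f_\chi)=\iota_r(f)\ot\varepsilon_r(\chi).
\end{equation}

In the model \eqref{eq:GL} at $v$, let
\[
\Phi(X)=\lambda_{1,v}(\det X)\,\mathbf 1_{\GL_n(\cO_v)}(X).
\]
Its partial Fourier transform has values in $\Lambda$. Let $\phi_\Lambda$ be the Schwartz function obtained from $\phi$ by replacing the component at $v$ by $\Phi$, and let $\phi_\chi$ be its specialization. Put $\varphi_\chi=\varphi\cdot(\chi\circ\lambda_1\circ\det)^{-1}$, and let $\pi_\chi$ be the corresponding twist of $\pi$. We twist the primed objects by the inverse characters. We need three properties of these data.

\begin{enumerate}
\item[(a)] We have $\theta(\varphi_\chi,\phi_\chi)=\theta(\cdot,(\wt\phi)_\chi)$, because $\lambda_1$ is trivial on the representatives $\det g_i$. If $\gamma\in H(F)$ is integral outside $S$, then $\lambda_{1,v}(\det\gamma)=1$ by the product formula. Hence $\omega(\gamma)\phi_\chi=(\omega(\gamma)\phi)_\chi$.
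\item[(b)] The doubling integrals at $S$ do not depend on $\chi$. By \eqref{eq:GL}, the doubling integral at $v$ is the additive volume of $\GL_n(\cO_v)$, which is $b_v(0)^{-1}$. So Proposition \ref{prop:rallis} gives
\[
\int_{[G]}\theta(\varphi_\chi,\phi_\chi)\,\theta(\varphi'_\chi,\phi'_\chi)\,dh=\frac{\mathfrak Z_S}{b^S(0)}\det(1-\Fr\mid M_{c,\chi}),\qquad M_{c,\chi}=H^1_c(U'_{v,\kb},\rho_\chi).
\]
\item[(c)] For $\chi=1$, the function $\Phi$ is obtained from $\mathbf 1_{\Mat_n(\cO_v)}$ by applying the inverse of the Godement--Jacquet series \cite{GJ}. This is an element of the spherical Hecke algebra of $G(F_v)$. It acts on $\fA$ by one of the two factors of $e_v$, and on $\fA'$ by the other.
\end{enumerate}

\subsection{Integrality}

The morphisms $\iota_r(f_\alpha)$ do not depend on $k$. They factor through a fixed quasi-compact open substack of $\Sht^r$, which we may assume to be a scheme after shrinking $K$ once and for all. A fixed multiple of each of them is defined with coefficients in $O$.

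The coefficient $\phi_\Lambda(s)\,\varepsilon_r$ on the special cycle is invariant under $K/K(v)$. So it descends to a morphism $p^*\xi^{\boxtimes r}\to\ell^{-C}\Lambda$ on the special cycle \emph{of level $K$}. The virtual class of that cycle is integral. Put $M_{c,\Lambda}=H^1_c(U'_{v,\kb},T\ot\xi)$. Integrating over the cycle, we obtain multilinear forms
\[
z_{r,\Lambda}(\phi;\,\cdot\,,f_\alpha)\colon M_{c,\Lambda}^r\to\ell^{-C}\Lambda .
\]
By \eqref{eq:twist}, their specializations are the forms $z_r(\phi_\chi;\,\cdot\,,f_{\alpha,\chi})$ for $\rho_\chi$. In the same way $z'_r$ and $B$ are interpolated with bounded denominators.

The module $M_{c,\Lambda}$ need not be free, so we pass to $L_\Lambda$. Let $\partial^i$ be the sum of the inertia cohomology groups $H^i(I_u,T)$ over the geometric points $u$ above $S$. Since $\xi$ is trivial on the decomposition groups above $S$, there is a $\Fr$-equivariant exact sequence
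\[
\partial^0\ot\Lambda\to M_{c,\Lambda}\to L_\Lambda\to\partial^1\ot\Lambda .
\]
Choose polynomials $Q_i$ over $O$, independent of $k$, such that $Q_i(\Fr)$ kills $\partial^i$ and no root of $Q_i$ has weight zero. Define $\kappa\colon L_\Lambda\to M_{c,\Lambda}$ by applying $Q_1(\Fr)$, lifting, and then applying $Q_0(\Fr)$. The map $\kappa$ commutes with $\Fr$. For each $\chi$, it induces a surjection from $L_\chi$ onto the weight zero quotient $M_\chi$ of $M_{c,\chi}$.

Equip $L_\Lambda$ with the form $\epsilon\,\kappa^*B$. Since $L_\Lambda$ is free and $r$ is fixed, the supertrace $P_{L_\Lambda}(\by;\by')$ lies in $\ell^{-C}\Lambda$. The characteristic polynomials of $\Fr$ on $L_\chi$ and on $M_{c,\chi}$ differ by a factor that comes from $\partial^0$ and $\partial^1$. Its value $c_S$ at $1$ is finite and non-zero, and it is independent of $\chi$ and $k$. By Lemma \ref{lem:lin}(2),
\[
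D_k(\chi)=c_S\det(1-\Fr\mid M_{c,\chi}),\qquad P_{L_\chi}(\by;\by')=c_S\,P_{M_{c,\chi}}(\kappa\by;\kappa\by').
\]

\subsection{The congruences}

Fix tuples $\bar\by$ and $\bar\by'$ in $H^1(U'_{\kb},T)$. The map $L_\Lambda\to H^1(U'_{\kb},T)$ is surjective, so we may lift them to tuples $\by$ and $\by'$ in $L_\Lambda$. The images of $\kappa\by$ and $\kappa\by'$ in $M$ do not depend on $k$. As $\bar\by$ and $\bar\by'$ vary, these images span $M^{\ot r}\ot M^{\ot r}$.

For part (1) of the theorem, enlarge $S$ beforehand so that $\gamma$ is integral outside $S$. Consider the following two elements of $\ell^{-C}\Lambda$:
\begin{align*}
x_k&=z_{r,\Lambda}(\omega(\gamma)\phi;\kappa\by,f_\alpha)-z_{r,\Lambda}(\phi;\kappa\by,f_\alpha),\\
x'_k&=\sum_\alpha z_{r,\Lambda}(\wt\phi;\kappa\by,f_\alpha)\,z'_{r,\Lambda}(\wt\phi';\kappa\by',f'_\alpha)-\frac{\mathfrak Z_S}{b^S(0)\,c_S}\,P_{L_\Lambda}(\by;\by').
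\end{align*}
By Lemma \ref{lem:lin}(2), at the trivial character we have $P_{M_{c,1}}=e_v\,L_S(\frac12,\pi)^{-1}P_M$. Together with (c), this shows that $x_k(1)$ and $x'_k(1)$ are the differences of the two sides in Theorem \ref{thm:tensor}(1) and (2), multiplied by a factor of $e_v$ and by $e_v$ respectively. These differences do not depend on $k$, and the multipliers have bounded valuation. So it suffices to prove that $x_k(1)$ and $x'_k(1)$ tend to $0$. The assertion for $z'_r$ in (1) is symmetric.

\subsubsection{The case $\rho\not\cong\rho'$}
If $d$ is odd, then every even Kolyvagin system on $M$ vanishes by Lemma \ref{lem:lin}(3). So all the terms in Theorem \ref{thm:tensor} are zero.

Suppose that $d$ is even, and choose the auxiliary data as in the second assertion of Proposition \ref{prop:aux}. Let $\chi$ be a character with $D_k(\chi)\ne0$. Then $1-\Fr$ is invertible on $M_{c,\chi}$. By Proposition \ref{prop:koly} for $\rho_\chi$ and Lemma \ref{lem:lin}(1), each system $z(\phi_\chi)$ is determined by its term with $r=0$. That term is the Petersson pairing with a classical theta function, which is $H(F)$-invariant. By (a), we conclude that $x_k(\chi)=0$.

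Next, the function $\theta(\varphi_\chi,\phi_\chi)$ lies in the span of the $f'_{\alpha,\chi}$, as one sees from its eigensystem and its behavior under $K/K(v)$. So (a) and (b) give
\[
\sum_\alpha z_0((\wt\phi)_\chi;f_{\alpha,\chi})\,z'_0((\wt\phi')_\chi;f'_{\alpha,\chi})=\frac{\mathfrak Z_S}{b^S(0)}\det(1-\Fr\mid M_{c,\chi}).
\]
Insert this into Lemma \ref{lem:lin}(1) and cancel the determinant. The result is $x'_k(\chi)=0$. Corollary \ref{cor:cong}(1) now proves the theorem in this case.

\subsubsection{The case $\rho\cong\rho'$}
Choose auxiliary data as in the first assertion of Proposition \ref{prop:aux}. The inertia group at $w$ acts on $\rho_\chi$ by a scalar character. This character has order greater than $2$ for all $\chi$ of order greater than $\ell^C$. For such $\chi$ we have $\rho_\chi\not\cong\rho'_\chi$.

The previous case holds at arbitrary level. We apply it to $\pi_\chi$, with the level $K(v)$ and the set $S\cup\{v\}$. Part (1) for $\pi_\chi$ says that $x_k(\chi)=0$. By (a), the value of the doubling integral in (b), and Lemma \ref{lem:lin}(2), part (2) for $\pi_\chi$ says that $x'_k(\chi)=0$. We conclude by Corollary \ref{cor:cong}(2). This completes the proof of Theorem \ref{thm:tensor}, and with it the proofs of Theorems \ref{thm:main} and \ref{thm:selmer}. \qed

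\end{document}
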